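\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\wait}{\mathtt{wait}}
\newcommand{\lc}{\textsc{Last-Coin}}

\title{Stochastic Scheduling on Identical Machines is PSPACE-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the complexity of scheduling independent stochastic jobs on identical machines so as to minimize the expected total completion time. The problem has been studied for over forty years, and the only known hardness for unit weights is a recent \#P-hardness result for its optimal value. We prove that it is PSPACE-complete, with unit weights and without precedence constraints or release dates.

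The hardness extends to policies and to approximation. It is PSPACE-hard to name the first job of an optimal policy. The expected total waiting time, which differs from the completion time by a policy-independent constant, is PSPACE-hard to approximate within $2^{|I|^{1-\varepsilon}}$ on inputs of length $|I|$.

Our main tool is the decomposition of an expected cost into threshold problems, which Wang, Gupta and Williams used to design probing algorithms. We space the thresholds so widely that each can be programmed separately. Every threshold problem is then trivial by itself, but serving all of them with one policy amounts to evaluating a quantified Boolean formula.
\end{abstract}

\section{Introduction}

Suppose that $n$ jobs must be run, without preemption, on $m$ identical machines. Job $j$ takes a random time $X_j$. The $X_j$ are independent and their distributions are known, but the scheduler learns $X_j$ only by watching $j$ run. A \emph{policy} chooses the start times $S_j$ on the basis of what it has seen so far, and it may leave machines idle. The goal is to minimize
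\[
\E\Big[\sum_j (S_j+X_j)\Big].
\]
A build server faces this problem when most tasks finish at once but a few hang for hours. So does a clinic in which a routine visit occasionally becomes a long procedure. One long job does little harm in either case. The damage comes when long jobs occupy all the machines while other jobs are still waiting.

With deterministic processing times, it is optimal to run the shortest jobs first \cite{BCS74}. The same rule, applied to expected times, is optimal on one machine \cite{Rot66} and for stochastically ordered jobs \cite{WVW86}. No such rule is known in general, and for a long time no hardness result was known either. Moseley, Pruhs, Uetz and Zhou \cite{MPUZ26} point out that the complexity had been open for over four decades, and they prove that computing the optimal value is \#P-hard. Hwang \cite{Hwa26} proves the same for Bernoulli jobs on two machines.

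Two questions remain. The first is the exact complexity of the problem. PSPACE-hardness is known when jobs have precedence constraints \cite{Pap85}, but that reduction does not apply to independent jobs (see the discussion in \cite{AHSU25}). The second is whether it is hard to \emph{act} optimally. Hardness of the value does not imply this: on Hwang's instances, shortest expected time first is an optimal policy. We answer both questions.

\subsection{Our results}

An instance $I$ consists of $m$ and the $n$ distributions. Each distribution is a finite list of positive integers with rational probabilities, written in binary, and $|I|$ is the length of this encoding.

\begin{theorem}\label{thm:complete}
Given an instance and a rational number $z$, it is $\PSPACE$-complete to decide whether some policy has expected total completion time at most $z$.
\end{theorem}

The hardness uses unit weights, and the membership proof allows arbitrary weights. So the weighted problem is $\PSPACE$-complete as well.

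The term $\sum_j\E[X_j]$ of the objective does not depend on the policy. What a policy $\pi$ controls is the expected total \emph{waiting time} $\wait(\pi)=\E[\sum_jS_j]$. We call $\pi$ an $\alpha$-approximation for waiting time if $\wait(\pi)$ is at most $\alpha$ times its minimum.

\begin{theorem}\label{thm:gap}
For every fixed $\varepsilon>0$, it is $\PSPACE$-hard to approximate $\min_\pi\wait(\pi)$ within a factor of $2^{|I|^{1-\varepsilon}}$.
\end{theorem}

The last theorem concerns policies rather than values. It applies in particular to the optimal policies for completion time, since these are also optimal for waiting time. We say that a circuit \emph{describes} a policy if it maps each history to the next job and its start time, and is consulted again after every start and completion.

\begin{theorem}\label{thm:policy}
Fix $\varepsilon>0$. Call a deterministic policy \emph{good} if it is a $2^{|I|^{1-\varepsilon}}$-approximation for waiting time.
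\begin{enumerate}
\item[(a)] It is $\PSPACE$-hard to output a job that some good policy starts first.
\item[(b)] If every instance has a good policy described by a circuit of size polynomial in $|I|$, then $\PSPACE=\Sigma_2^p$.
\end{enumerate}
\end{theorem}

These results have limits. Our instances have $\Theta(n)$ machines, supports of polynomial size, and exponentially large processing times. On them $\sum_j\E[X_j]$ is far larger than the waiting time. Hence we do not obtain hardness of approximation for the completion time itself, and we do not determine the complexity for a fixed number of machines.

\subsection{Techniques}

\subsubsection{Reduction from threshold problems}

Wang, Gupta and Williams \cite{WGW22} approximate an expected cost $\E[f]$ by a sum $\sum_t 2^t\Pr(f>2^t)$ over geometric thresholds. Each term is a problem about coins, which they call the $i$-heads problem. They solve each term separately, and combine the solutions by an adaptive binary search over the thresholds.

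Scheduling has a decomposition of the same kind. For a threshold $s$, say that a job shows heads if it runs for time at least $s$. If the policy finds $m$ heads early on, all the machines are blocked, and the remaining jobs wait until time $s$. So each threshold contributes an $m$-heads problem, in which the policy wants the $m$-th head to come last.

We use this decomposition to prove hardness. We choose thresholds $s_1\ll s_2\ll\dots\ll s_K$ with probabilities that fall so quickly that the terms do not interact. Each term can then be made to penalize a prescribed family of $m$-sets of jobs. The binary search of \cite{WGW22} has no counterpart here, because a running job looks the same for all thresholds. The policy could wait to see how long the job really is, but we make waiting too expensive by adding one more threshold below all the others.

\subsubsection{The \textsc{Last-Coin} game}

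What remains is a combinatorial game. The set of heads is an unknown member of a given family. The player flips the coins one at a time, and must make sure that the last coin is a head.

The player's only power is the choice of order, and we use it to simulate existential quantifiers. There is a coin for every literal, and flipping one of two complementary coins sets that literal to false. The outcomes of other coins simulate universal quantifiers. At the end, the player needs an unflipped literal in a clause chosen by the adversary.

The difficulty is to stop the player from looking ahead. For each coin $v$ that should not be flipped yet, we add sets in which $v$ is the only coin certain to be a head. A player who follows the quantifier order is warned in time and can save $v$. A player who looks ahead has already spent it.

\subsection{Related Work}

The closest works are \cite{MPUZ26} and \cite{Hwa26}. Their \#P-hardness results hold for narrower classes of instances than ours: two-point distributions in the first, and Bernoulli jobs on two machines in the second. Both concern the computation of an expected cost. Our reduction is different, and its difficulty lies in the decisions. Two of its ingredients do appear in \cite{Hwa26}. Hwang's lower bound for list policies balances sizes against probabilities so that many scales contribute equally. He also bounds start times by the total size of all but the $m-1$ largest jobs. The view of long jobs as clogging machines is central in Gupta, Moseley and Zhou \cite{GMZ23}.

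Papadimitriou \cite{Pap85} introduced games against nature and the PSPACE-hardness of scheduling with precedence constraints. Dean, Goemans and Vondr\'ak \cite{DGV05} proved PSPACE-hardness results for adaptive stochastic packing. Like them, we rely on the link between adaptivity and alternation, and our starting point is the PSPACE-completeness of quantified Boolean formulas \cite{SM73}.

On the algorithmic side, the model of policies is due to M\"ohring, Radermacher and Weiss \cite{MRW84}. If the squared coefficients of variation are at most $\Delta$, the completion time can be approximated within $O(\Delta)$ \cite{MSU99}, and even within $O(\sqrt\Delta)$ \cite{ASV26}. For arbitrary distributions, Im, Moseley and Pruhs \cite{IMP15} obtain the ratio $O(\log^2n+m\log n)$. For Bernoulli jobs, the results of \cite{GMZ23,AHSU25} have led to a quasi-polynomial approximation scheme \cite{Hwa26}. Theorem~\ref{thm:gap} shows that, unless $\mathsf P=\PSPACE$, a guarantee like that of \cite{IMP15} cannot survive the removal of the constant $\sum_j\E[X_j]$.

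\section{From Threshold Problems to Schedules}\label{sec:framework}

This section turns a coin game into a scheduling instance, with one threshold for each part of the game. We first define the game and state the reduction.

\begin{definition}[\lc]
A game consists of a set $J$ of $n$ coins, an integer $m$ with $1\le m<n$, and $K\ge1$ \emph{boxes} $(C_t,A_t)$ with $C_t\subseteq A_t\subseteq J$ and $|C_t|\le m\le|A_t|$. Let
\[
\F_t=\{Q: C_t\subseteq Q\subseteq A_t,\ |Q|=m\},\qquad \F=\F_1\cup\dots\cup\F_K .
\]
A \emph{strategy} flips all the coins, one at a time, choosing each on the basis of the earlier outcomes. It \emph{wins} if, whenever the set of heads is some $Q\in\F$, the coin that it flips last belongs to $Q$.
\end{definition}

A single box with $C_t\neq\emptyset$ is won by saving a coin of $C_t$ for the end. Appendix~\ref{app} has small examples with several boxes.

\begin{lemma}[Reduction from threshold problems]\label{lem:reduction}
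Let a game and a power of two $\Lambda\ge4n$ be given, and put $U=5Kn^28^n$. In time polynomial in $n$, $K$ and $\log\Lambda$, one can construct an instance $I$ with job set $J$, with $m$ machines, and with $|I|=O(n^3K^2\log\Lambda)$, such that the following hold.
\begin{enumerate}
\item[(a)] If the game has a winning strategy, then some policy has $\wait(\pi)\le U$.
\item[(b)] If a deterministic policy has $\wait(\pi)<\Lambda/2$, then the game has a winning strategy. Its first flip can be taken to be any job that $\pi$ starts first.
\end{enumerate}
\end{lemma}

\paragraph{The instance.}
For $0\le t\le K$, let $q_t=\Lambda^{-1-(m+1)t}$. The thresholds are
\[
s_0=\Lambda^m,\qquad s_t=\Lambda^{1+m-|C_t|}\,q_t^{-m}\quad(1\le t\le K).
\]
Every job takes the value $s_0$ with probability $q_0$. For $t\ge1$, let
\[
\Pr(X_j=s_t)=\begin{cases}q_t& j\in C_t,\\ q_t/\Lambda& j\in A_t\setminus C_t,\\ 0&\text{otherwise.}\end{cases}
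\]
With the remaining probability, $X_j=1$. We call $j$ \emph{long} if $X_j>1$, and \emph{short} otherwise.

We have $q_t^{-m}\le s_t\le\Lambda^{m+1}q_t^{-m}$ for all $t$, and $q_{t+1}=\Lambda^{-(m+1)}q_t$. Since also $s_{t+1}\ge\Lambda q_{t+1}^{-m}$, it follows that $1<s_0<s_1<\dots<s_K$. Moreover,
\begin{equation}\label{eq:tail}
\Pr(X_j\ge s_t)\le 2q_t .
\end{equation}
In particular, each job is long with probability at most $2/\Lambda$. So any fixed set of jobs is entirely short with probability at least $1-2n/\Lambda\ge1/2$. The instance consists of $O(nK)$ numbers with $O(Km^2\log\Lambda)$ bits each, which gives the bound on $|I|$.

\paragraph{The threshold decomposition.}
For an $m$-set $Q$, let $M_Q=\min_{j\in Q}X_j$ if all jobs of $Q$ are long, and $M_Q=0$ otherwise. This is the time for which $Q$ can block all the machines. The next claim says that threshold $s_t$ contributes $\Lambda$ to $\E[M_Q]$ when $Q\in\F_t$, and that all other contributions are bounded independently of $\Lambda$.

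\begin{claim}\label{clm:decomp}
Let $Q$ be an $m$-set.
\begin{enumerate}
\item[(i)] If $Q\in\F_t$, then $s_t\cdot\Pr(X_j=s_t\text{ for all }j\in Q)=\Lambda$.
\item[(ii)] $\E[M_Q]\le\Lambda\cdot|\{t:Q\in\F_t\}|+K4^n$.
\end{enumerate}
\end{claim}

\begin{proof}
Write $\E[M_Q]=\sum_{t=0}^Ks_t\Pr(M_Q=s_t)$. By \eqref{eq:tail}, the term $t=0$ is at most $s_0(2q_0)^m=2^m$. For $t\ge1$, the event $M_Q=s_t$ can occur in two ways.

First, all jobs of $Q$ may equal $s_t$. This requires $Q\subseteq A_t$, and then its contribution is
\[
s_t\,q_t^m\Lambda^{-|Q\setminus C_t|}=\Lambda^{1+m-|C_t|-|Q\setminus C_t|}=\Lambda^{1-|C_t\setminus Q|}.
\]
This is $\Lambda$ if $Q\in\F_t$, which proves (i), and it is at most $1$ otherwise.

Second, all jobs of $Q$ may be at least $s_t$, with one of them at least $s_{t+1}$. This requires $t<K$, and its contribution is at most
\[
s_t\cdot m\,(2q_t)^{m-1}\cdot 2q_{t+1}\le m2^m\cdot\Lambda^{m+1}\cdot\Lambda^{-(m+1)}=m2^m .
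\]
Finally, $2^m+K(1+m2^m)\le K(m+2)2^m\le K4^n$, which proves (ii).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:reduction}(a) (From strategies to policies)}

Take a winning strategy. The policy starts one job at each of the times $0,1,2,\dots$, in the order that the strategy dictates. A job counts as a head if it is still running one time unit after its start. A machine is available at each of these times as long as fewer than $m$ heads have been seen. If the policy sees $m$ heads while jobs remain, then from that moment on it starts the remaining jobs in a fixed order, whenever a machine is free.

If there are fewer than $m$ long jobs, then every job starts before time $n$. The same is true if the set of long jobs belongs to $\F$, because the strategy then flips the $m$-th head last.

In every other case, let $Q$ consist of the $m$ largest jobs, all of which are long. After time $n$, no machine is idle while a job waits. Some machine runs none of the $m-1$ largest jobs, so its total load is at most $nM_Q$. Every job therefore starts by time $n+nM_Q$. Furthermore, either $Q\notin\F$ or some job outside $Q$ is long. So in every realization, and for every job $i$,
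\[
S_i\le n+n\sum_{|Q|=m}M_Q\Big(\mathbf 1[Q\notin\F]+\sum_{j\notin Q}\mathbf 1[j\text{ is long}]\Big).
\]
For $j\notin Q$, the variables $X_j$ and $M_Q$ are independent. By Claim~\ref{clm:decomp}(ii), the expectation of each term of the outer sum is at most
\[
K4^n+(K\Lambda+K4^n)\cdot\frac{2n}{\Lambda}\le 2K4^n+2nK\le4K4^n .
\]
There are at most $2^n$ terms, so $\E[S_i]\le5Kn8^n$. Summing over $i$ gives $\wait(\pi)\le U$. \qed

\subsection{Proof of Lemma~\ref{lem:reduction}(b) (From policies to strategies)}

Before time $s_0$, no long job can finish. So up to that time, the behavior of a deterministic policy depends only on which jobs are long. For a set $Q$, the \emph{frozen run} of the policy on $Q$ is its run during $[0,s_0)$ when the long jobs are exactly those of $Q$. We call the policy \emph{prompt} if, for every $Q\in\F$, its frozen run on $Q$ starts all $n$ jobs. The two claims below prove part (b).

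\begin{claim}\label{clm:prompt}
A deterministic policy with $\wait(\pi)<\Lambda/2$ is prompt.
\end{claim}

\begin{proof}
Suppose that the frozen run on some $Q\in\F_t$ does not start the job $i$. Let $Q'\subseteq Q$ be the set of long jobs that it does start.

Suppose first that $Q'\neq Q$. Consider the realization in which the jobs of $Q'$ take time $s_0$ and all other jobs are short. Before time $s_0$, the run on this realization is the frozen run on $Q$, because the jobs of $Q\setminus Q'$ are not started in it. Hence $S_i\ge s_0$. The realization has probability at least $q_0^{m-1}/2$, so
\[
\wait(\pi)\ge s_0\,q_0^{m-1}/2=\Lambda/2 .
\]

Suppose now that $Q'=Q$. Consider the realization in which the jobs of $Q$ take time $s_t$ and all other jobs are short. Job $i$ does not start before time $s_0$. During $[s_0,s_t)$, the jobs of $Q$ occupy all $m$ machines. Hence $S_i\ge s_t$. By Claim~\ref{clm:decomp}(i), the realization has probability at least $\Lambda/(2s_t)$, so again $\wait(\pi)\ge\Lambda/2$.
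\end{proof}

\begin{claim}\label{clm:strategy}
A prompt policy yields a winning strategy that flips the coins in the order of their start times. Ties may be broken by any fixed rule.
\end{claim}

\begin{proof}
The player simulates the policy during $[0,s_0)$ and flips a coin whenever the corresponding job is started. A tail finishes after one time unit, and a head keeps running. Any coins that remain at time $s_0$ are flipped in a fixed order.

If the set of heads is $Q\in\F$, the simulation is the frozen run on $Q$, so it starts every job. Suppose that the last job is not in $Q$. At its start time, that job and all $m$ jobs of $Q$ are running. This is impossible on $m$ machines.
\end{proof}

\section{The \textsc{Last-Coin} Game}\label{sec:game}

We now encode quantified Boolean formulas in the game. We use formulas of the form
\begin{equation}\label{eq:qbf}
\Phi=\exists x_1\forall y_1\cdots\exists x_k\forall y_k\ \bigwedge_{r=1}^N\big(y\in R_r\ \Rightarrow\ D_r(x)\big).
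\end{equation}
Here the $R_r$ are \emph{pairwise disjoint} subcubes of $\{0,1\}^k$. Each $D_r$ is a disjunction, possibly empty, of literals of the $x$-variables.

Every prenex CNF formula can be put in this form in polynomial time. First delete tautological clauses, and append innermost universal variables that encode a clause index in binary. Let $R_r$ say that the index is $r$ and that all universal literals of clause $r$ are false. Let $D_r$ consist of the existential literals of clause $r$. Finally, insert dummy variables so that the quantifiers alternate. Hence deciding whether \eqref{eq:qbf} is true is $\PSPACE$-complete \cite{SM73}.

\begin{lemma}[Formulas as games]\label{lem:game}
Given $\Phi$ as in \eqref{eq:qbf}, one can construct in polynomial time a game whose coins include the literals $x_1$ and $\bar x_1$, such that the following hold.
\begin{enumerate}
\item[(a)] If $\Phi$ is true, then the game has a winning strategy.
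\item[(b)] Every winning strategy begins by flipping $x_1$ or $\bar x_1$, and $\Phi$ is true when the flipped literal is set to false.
\end{enumerate}
In particular, the game has a winning strategy if and only if $\Phi$ is true.
\end{lemma}

\paragraph{The coins.}
There are \emph{control} coins and \emph{data} coins. The control coins are:
\begin{itemize}
\item the two \emph{literals} $x_i,\bar x_i$ of each \emph{stage} $i=1,\dots,k+1$, where stage $k+1$ does not occur in $\Phi$;
\item a \emph{reserve} coin $e$;
\item two \emph{blocks} $B$ and $B'$, with $k+8$ coins each.
\end{itemize}
The data coins are $y_1,\dots,y_k$ and $k+5$ \emph{padding} coins. So $n=6k+24$, and we set
\[
m=n-(k+5)=5k+19 .
\]
For a set $Q$ of heads, let $Z(Q)$ be the set of control coins outside $Q$. Let $y(Q)\in\{0,1\}^k$ record which of the coins $y_i$ lie in $Q$.

\paragraph{Protected coins and signatures.}
Since $\binom{k+8}{2}\ge n$, we can give every coin $v$ its own two-element \emph{name} $B[v]\subseteq B$, and likewise its own name $B'[v]\subseteq B'$.

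A stage $i\le k$ \emph{protects} the following coins: the literals of all later stages, the coins $y_i,\dots,y_k$, the reserve $e$, the block $B'$, and the padding. Stage $k+1$ protects the block $B$. If stage $i$ protects $v$, we define the \emph{signature}
\[
\Sigma(i,v)=\begin{cases}\{x_i,\bar x_i\}\cup B[v]& i\le k,\\ \{x_{k+1},\bar x_{k+1}\}\cup B'[v]& i=k+1.\end{cases}
\]
It consists of four control coins, and it contains neither $v$ nor $e$.

\paragraph{The family.}
An $m$-set $Q$ belongs to $\F$ if it satisfies at least one of the following conditions.
\begin{enumerate}
\item[(F1)] $Z(Q)=\emptyset$.
\item[(F2)] $Z(Q)=\{c\}$, and there is an $r$ such that $y(Q)\in R_r$ and $c$ is not a literal of $D_r$.
\item[(F3)] Some stage $i$ protects a coin $v\in Q$ such that $\Sigma(i,v)\subseteq Z(Q)$ and $|Z(Q)\setminus\Sigma(i,v)|\le1$.
\end{enumerate}
Fix the set $Z(Q)$, together with the index $r$ in (F2) or the pair $(i,v)$ in (F3). What remains of the condition is that certain coins are in $Q$ and certain others are not, which is a box. After discarding empty boxes, $\F$ is a union of $O(nN+n^3)$ boxes. At least one box remains, because (F1) holds for the $4k+19$ control coins together with any $k$ data coins.

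\subsection{Proof of Lemma~\ref{lem:game}(a) (The player's strategy)}

Let the set of heads be $Q\in\F$, and fix one of the conditions that it satisfies. Then $Z(Q)$ consists of at most one signature and at most one further coin, which we call the \emph{stray} tail. We use two facts.
\begin{itemize}
\item A signature contains either both literals of a stage or neither.
\item If a coin other than $e$ is the stray tail, then $e\in Q$.
\end{itemize}
To \emph{save} a coin means to flip all the other coins before it. It suffices to show that the player always saves an unflipped coin of $Q$.

The player follows a winning strategy of the existential player for $\Phi$, and handles the stages $i=1,\dots,k+1$ in order. At stage $i$, she chooses the value of $x_i$ given $y_1,\dots,y_{i-1}$; the choice is arbitrary for $i=k+1$. She then flips the literal of stage $i$ that is \emph{false}. If it is a head, she flips $y_i$ (when $i\le k$) to learn its value, and goes on to the next stage. If it is a tail, she flips the other literal of stage $i$, and there are two cases.

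\paragraph{Case 1: the other literal is a head.}
The tail does not belong to a signature, so it is the stray tail. She saves $e$.

\paragraph{Case 2: both literals are tails.}
At most one of them is stray. So $Q$ satisfies (F3) with a signature $\Sigma(i,v)$ of this stage. She flips all of $B$ if $i\le k$, and all of $B'$ if $i=k+1$. The tails in that block are the name of $v$ and possibly the stray tail. If there are three tails, she saves $e$. If there are two, they identify $v$, and she saves $v$, which lies in $Q$. She has not flipped $v$: so far she has flipped only literals of stages up to $i$, the coins $y_1,\dots,y_{i-1}$, and this block, and stage $i$ protects none of these.

\paragraph{All stages show heads.}
Suppose finally that she passes all $k+1$ stages without seeing a literal that is a tail. Then $Z(Q)$ contains no signature, so $Q$ satisfies (F1) or (F2). She also knows $y(Q)$. If $y(Q)$ lies in no subcube $R_r$, then $Q$ satisfies (F1), and she saves $e$. Otherwise $y(Q)$ lies in exactly one $R_r$. Since her choices satisfy $\Phi$, the clause $D_r$ contains a true literal, which she has not flipped. Under both (F1) and (F2), every literal of $D_r$ lies in $Q$. She saves this literal. \qed

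\subsection{Proof of Lemma~\ref{lem:game}(b) (The adversary's strategy)}

Consider a strategy whose first flip is not as described in (b). Either this flip is not a literal of stage $1$, or setting the flipped literal to false makes $\Phi$ false. In the second case, fix a winning strategy of the universal player for the rest of the formula. We construct a set $Q\in\F$ on which the player loses.

The adversary answers the flips adaptively until he commits to a \emph{plan}. A plan is a set $H$ of exactly $m+1$ heads, and hence $k+4$ tails, that agrees with all earlier answers. After committing, he answers according to $H$.

\paragraph{Before the plan.}
The \emph{current stage} $i\le k$ is the first stage in which neither literal has been flipped. The adversary maintains the following invariant. The values of $x_h$ and $y_h$ are fixed for all $h<i$, and the only flipped coins are literals of stages $h<i$ and coins $y_h$ with $h<i$. He responds to the next flip as follows.
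\begin{enumerate}
\item A literal of an earlier stage is a head. A coin $y_h$ with $h<i$ shows its fixed value.
\item A literal of stage $i$ is a head. The adversary sets this literal to false, and fixes $y_i$ by the universal player's strategy. If $i<k$, the current stage becomes $i+1$. If $i=k$, he commits to the \emph{final plan} below.
\item Any other coin $v$ is a head, and he commits to the \emph{plan for $v$} below.
\end{enumerate}
If the first flip is not a literal of stage $1$, then rule 3 applies at once, and no universal strategy is needed.

Up to and including the flip at which he commits, at most $3k+1<m$ coins are flipped. In particular, he always commits.

\paragraph{The plan for $v$.}
The coin $v$ is either protected by the current stage $i$ or lies in $B$. Let $\Sigma=\Sigma(i,v)$ in the first case, and $\Sigma=\Sigma(k+1,v)$ in the second. By the invariant, no coin of $\Sigma$ has been flipped. The tails of the plan are:
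\begin{itemize}
\item the four coins of $\Sigma$;
\item the coins $y_h$ with $h<i$ whose fixed value is $0$;
\item enough padding coins, other than $v$, to make $k+4$ tails in total.
\end{itemize}
This is possible because none of the $k+5$ padding coins was flipped before $v$.

\paragraph{The final plan.}
All of $x$ and $y$ are now fixed. The tails of the plan are the coins $y_h$ with value $0$, and enough padding coins to make $k+4$ tails. Since the universal player has won, there is an $r$ such that $y\in R_r$ and all literals of $D_r$ are false. A false literal is the first one flipped in its stage. So all literals of $D_r$ have already been flipped.

\paragraph{The losing set.}
Let the play run to the end with answers from $H$. Let $c$ be the last coin of $H$ to be flipped, and put $Q=H\setminus\{c\}$. Then $|Q|=m$. The coin $c$ is flipped after the adversary commits, since fewer than $m$ coins have been flipped by then.

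When the set of heads is $Q$, the play is the same up to the flip of $c$. So all coins of $Q$ are flipped before $c$, and the last coin is not in $Q$. It remains to check that $Q\in\F$.
\begin{itemize}
\item Under the plan for $v$, we have $c\neq v$, so $v\in Q$. Also $Z(Q)$ is $\Sigma$ or $\Sigma\cup\{c\}$. Thus (F3) holds.
\item Under the final plan, if $c$ is a data coin, then $Z(Q)=\emptyset$ and (F1) holds.
\item Under the final plan, if $c$ is a control coin, then $Z(Q)=\{c\}$ and $y(Q)=y\in R_r$. The coin $c$ is not a literal of $D_r$, because those were flipped by the time the adversary committed. Thus (F2) holds.
\end{itemize}
Hence the strategy does not win. \qed

\section{The Scheduling Problem}

We now combine the two reductions. Given $\Phi$, let $I(\Phi,\Lambda)$ be the instance obtained by applying Lemma~\ref{lem:game} and then Lemma~\ref{lem:reduction}. A randomized policy is a mixture of deterministic ones, so
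\begin{equation}\label{eq:gap}
\Phi\text{ true}\ \Rightarrow\ \min_\pi\wait(\pi)\le U,\qquad\qquad
\Phi\text{ false}\ \Rightarrow\ \min_\pi\wait(\pi)\ge\Lambda/2 .
\end{equation}
The bound $U$ does not depend on $\Lambda$. The only other ingredient we need is the following upper bound, which also shows that the minimum is attained.

\begin{lemma}[Membership]\label{lem:member}
For any nonnegative integer weights $w_j$, an optimal policy for $\E[\sum_jw_j(S_j+X_j)]$ exists, and its value can be computed in polynomial space.
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:member} (Membership)}

It suffices to consider deterministic policies. We first show that start times may be assumed to be integers. Replace every $S_j$ by $\lfloor S_j\rfloor$. The schedule stays feasible, because $S_i+X_i\le S_j$ implies $\lfloor S_i\rfloor+X_i\le\lfloor S_j\rfloor$.

The rounded schedule can also be produced by a policy. The starts of the original policy in $[\tau,\tau+1)$, for an integer $\tau$, depend only on the completions with $S_i+X_i<\tau+1$. These are exactly the completions with $\lfloor S_i\rfloor+X_i\le\tau$, and the rounded schedule has seen them by time $\tau$.

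If all machines are idle while jobs remain, then nothing is learned until the next start, and the rest of the schedule can be shifted earlier. So we may assume that every start time is at most $T$, the sum of the largest possible values of the $X_j$.

Such a policy is a decision tree with two kinds of actions. One waits for the next completion. The other starts a given job at a given integer time $\tau\le T$, unless some job completes first. Each action ends with a start or a completion, so the depth is at most $2n$. There are finitely many such trees, so an optimal policy exists.

For a history $h$, let $V(h)$ be the minimum, over all continuations, of $\E[\mathbf 1_h\sum_jw_j(S_j+X_j)]$. Here $\mathbf 1_h$ indicates that the processing times are consistent with $h$. At a complete history, $V(h)$ is its cost times its probability. At any other history, $V(h)$ is the minimum over actions of $\sum_{h'}V(h')$, where $h'$ ranges over the outcomes of the action.

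Every $V(h)$ is an integer of polynomial length divided by the product of all denominators in the input. Histories, actions and outcomes have polynomial length too. A depth-first evaluation therefore computes the value of the empty history in polynomial space. \qed

\subsection{Proof of Theorems~\ref{thm:complete} and~\ref{thm:gap}}

For Theorem~\ref{thm:complete}, membership follows from Lemma~\ref{lem:member}. For hardness, let $\Lambda$ be the smallest power of two above $2U$, and let $z=U+\sum_j\E[X_j]$. By \eqref{eq:gap}, some policy has expected total completion time at most $z$ if and only if $\Phi$ is true.

For Theorem~\ref{thm:gap}, let $\Lambda=2^g$. We have $|I|=O(n^3K^2g)$ and $\log(2U)=O(n+\log K)$. So if $g$ is a sufficiently large polynomial in $n$ and $K$, depending on $\varepsilon$, then
\begin{equation}\label{eq:param}
2^{|I|^{1-\varepsilon}}\cdot U<\Lambda/2 .
\end{equation}
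An approximation within $2^{|I|^{1-\varepsilon}}$ then distinguishes the two cases of \eqref{eq:gap}. \qed

\subsection{Proof of Theorem~\ref{thm:policy}}

Choose $\Lambda$ as in \eqref{eq:param}. If $\Phi$ is true, then every good policy for $I(\Phi,\Lambda)$ has $\wait(\pi)<\Lambda/2$.

\paragraph{Part (a).}
Let $\Psi$ be any quantified Boolean formula, and consider
\[
\exists x_1\,\big[(x_1\wedge\Psi)\vee(\bar x_1\wedge\neg\Psi)\big].
\]
This formula is true, and the only value of $x_1$ that makes it true is the truth value of $\Psi$. Convert it to prenex CNF in the standard way, and then to a formula $\Phi$ of the form \eqref{eq:qbf}. These steps keep $x_1$ outermost and preserve the truth value for each value of $x_1$.

Let $j$ be a job that a good policy starts first. By Lemma~\ref{lem:reduction}(b), some winning strategy begins by flipping $j$. By Lemma~\ref{lem:game}(b), we have $j=\bar x_1$ if $\Psi$ is true, and $j=x_1$ if $\Psi$ is false. So $j$ decides $\Psi$.

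\paragraph{Part (b).}
Suppose that good policies always have circuits of size at most $p(|I|)$, for a polynomial $p$. We claim that $\Phi$ is true if and only if
\begin{quote}
there is a circuit of size at most $p(|I|)$ such that, for every $Q\in\F$, its frozen run on $Q$ is feasible and starts all jobs.
\end{quote}
If $\Phi$ is true, the circuit of a good policy has this property, by Claim~\ref{clm:prompt}. Conversely, the proof of Claim~\ref{clm:strategy} uses only these frozen runs, so it turns any such circuit into a winning strategy. Then $\Phi$ is true by Lemma~\ref{lem:game}.

Membership in $\F$ can be tested in polynomial time, and a frozen run takes $O(n)$ evaluations of the circuit. So the displayed statement is a $\Sigma_2^p$ predicate, and $\PSPACE=\Sigma_2^p$. \qed

\appendix
\section{Two Small Games}\label{app}

\begin{example}
Let $m=2$, $J=\{a,b,c\}$, and let $\F$ consist of all three pairs, each as its own box. Every box alone is easy to win. Together they cannot be won, since the first two coins flipped may be the two heads. So every policy for the corresponding instance has waiting time at least $\Lambda/2$.
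\end{example}

\begin{example}
Let $m=2$, $J=\{a,b,c,d\}$ and $\F=\{\{a,b\},\{c,d\}\}$. No fixed order wins, because its last coin misses one of the two sets. An adaptive player flips $a$, and then saves $b$ if she sees a head and $c$ otherwise. So some policy for the corresponding instance has waiting time at most $U$. By Claims~\ref{clm:prompt} and~\ref{clm:strategy}, every policy that fixes the order of the jobs in advance has waiting time at least $\Lambda/2$. The ratio is unbounded as $\Lambda$ grows, with only four jobs and two machines.
\end{example}

\end{document}
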